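# Computational barriers in permutation-invariant signal detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the detection of a signal matrix or tensor of side $p$ in additive Gaussian noise, assuming only that the problem is invariant under relabeling of the indices. We prove that the low-degree conjecture for these models, with a loss of $p^{\varepsilon}$ in signal strength for any $\varepsilon>0$, is equivalent to a weak form of the partite planted clique hypothesis for hypergraphs. Matrices require the hypothesis only for graphs. A single reduction turns any low-degree lower bound into a lower bound against all efficient tests. In the hard regime, the power of every efficient test is given by the truncated likelihood ratio, up to any prescribed inverse polynomial error. As a consequence, the computational detection boundary of every permutation-invariant parameter set is determined, within a factor $p^{o(1)}$, by one explicit norm, and one linear-time test attains all of these boundaries.

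## 1. Introduction

Many detection problems for large matrices and tensors can be solved by exhaustive search at signal levels where all known efficient tests fail. Evidence that such a gap is real comes in two main forms. The first is a reduction from a benchmark such as planted clique, as in Berthet and Rigollet [3] and Ma and Wu [21]. A reduction constrains all efficient algorithms, but each family of signals has needed its own construction. The second is the low-degree method [2, 16, 18, 25], which needs only a moment calculation but constrains only polynomials. The claim that its predictions hold for all efficient algorithms is the *low-degree conjecture*. In its general form this conjecture is false, even under permutation symmetry [9, 22].

This leaves a basic question: is there a broad class of models in which a low-degree lower bound always yields a reduction? We show that there is, namely the Gaussian model of [21] with the submatrix replaced by an arbitrary signal.

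### 1.1. Problem formulation

Fix an integer $d\ge2$. We observe the array
$$X=\theta+Z\in\mathbb R^{[p]^d},$$
where $Z$ has independent $N(0,1)$ entries, and we denote its law by $\mathbb P_\theta$. The symmetric group $S_p$ acts on arrays by relabeling all $d$ indices simultaneously. The larger group $S_p^d$ relabels each index separately. Let $G$ be either group. For a nonempty $G$-invariant set $\mathcal M$ of arrays, we test $\theta=0$ against $\theta\in\mathcal M$. The Type-I+II error of a test $\phi$ is
$$\mathcal E(\phi)=\mathbb P_0\{\phi=1\}+\sup_{\theta\in\mathcal M}\mathbb P_\theta\{\phi=0\}.$$
Submatrix detection is the case where $d=2$ and $\theta$ is supported on a block of size at least $k\times k$ with entries at least $\lambda$.

We also consider the Bayesian problem. A prior $\Pi$ is *exchangeable* if it is $S_p$-invariant. All priors are assumed to have finite moments. Let $\mathbb P_{\Pi,\lambda}$ be the law of $\lambda\theta+Z$ with $\theta\sim\Pi$. The *degree-$D$ likelihood ratio* $L^{\le D}_{\Pi,\lambda}$ is the unique polynomial of degree at most $D$ such that
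$$\mathbb E_0\big[q\,L^{\le D}_{\Pi,\lambda}\big]=\mathbb E_{\Pi,\lambda}\,q\qquad\text{whenever }\deg q\le D.\tag{1}$$
For independent $\theta,\theta'\sim\Pi$, its norm in $L^2(\mathbb P_0)$ satisfies [18]
$$\big\|L^{\le D}_{\Pi,\lambda}\big\|_2^2=\sum_{r=0}^D\frac{\lambda^{2r}}{r!}\,\mathbb E\langle\theta,\theta'\rangle^r,\qquad \mathbb E\langle\theta,\theta'\rangle^r=\big\|\mathbb E\,\theta^{\otimes r}\big\|_F^2\ge0.\tag{2}$$

**Definition 1.** A sequence of priors $\Pi=\Pi_p$ is *low-degree hard* if $\|L^{\le D}_{\Pi,1}\|_2=O(1)$ as $p\to\infty$ for every fixed $D$. Equivalently, every fixed moment of $\langle\theta,\theta'\rangle$ is bounded.

This is weaker than the usual premise of the low-degree conjecture, in which $D$ grows with $p$.

### 1.2. The penalty incurred by complexity constraints

Our benchmark is the partite planted clique problem of Brennan and Bresler [5], where the vertices come in known parts and the clique meets each part once. We assume only that a noisy version cannot be solved with vanishing error (Hypothesis 1). There are three results.

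1. *Low-degree hardness implies computational hardness* (Theorem 1). If $\Pi$ is exchangeable and low-degree hard, and $\lambda\le p^{-\varepsilon}$, then no efficient test distinguishes $\mathbb P_{\Pi,\lambda}$ from $\mathbb P_0$ with nonvanishing advantage. Nothing is assumed about rank, sparsity, signs or independence.

2. *One norm governs all minimax problems* (Theorem 2). There is an explicit norm $\|\cdot\|_G$ such that a fixed linear-time test succeeds when $\inf_{\mathcal M}\|\theta\|_G\ge C\sqrt{\log p}$. All efficient tests fail when $\inf_{\mathcal M}\|\theta\|_G\le p^{-\varepsilon}$.

3. *The hypothesis is necessary* (Theorem 3). The first conclusion, taken over all $d$, implies the hypothesis. In this sense noisy partite planted clique is complete for the whole class.

For matrices and $G=S_p^2$, let $r=\theta\mathbf 1/\sqrt p$ and $c=\theta^{\top}\mathbf 1/\sqrt p$. Then $\|\theta\|_G$ is the largest of
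$$\frac{|\mathbf 1^\top\theta\mathbf 1|}{p},\quad \frac{\|\theta\|_F}{\sqrt p},\quad \|\theta\|_\infty,\quad \max_i\frac{\|\theta_{i\cdot}\|_F\vee\|\theta_{\cdot i}\|_F}{p^{1/4}},\quad \frac{\|r\|_F\vee\|c\|_F}{p^{1/4}},\quad \|r\|_\infty\vee\|c\|_\infty .$$
Finding a computational boundary thus amounts to evaluating a formula. Here are four examples, with $G=S_p^d$.

| Signal, up to relabeling | Its norm |
|---|---|
| A $k\times k$ block with all entries $\lambda$ | $\lambda(1\vee k^2/p)$ |
| $\lambda v^{\otimes d}$, with $v$ a balanced sign vector | $\lambda p^{d/4}$ |
| Any $k\times k$ block with entries $\pm\lambda$ and zero row and column sums | $\lambda(1\vee k/\sqrt p)$ |
| $\theta_{ijl}=\lambda(\mathbf 1\{i\cdot j=l\}-1/p)$, for any group of order $p$ | $(1+o(1))\lambda p^{1/4}$ |

The first row gives the exponents of Ma and Wu, and the second gives those of tensor PCA. In the third row the pattern is known and may have any rank. In the fourth, the algebraic structure does not help an efficient test. In these last two cases, a scan over all relabelings already succeeds when $\lambda\gg\sqrt{(\log p)/k}$ and $\lambda\gg\sqrt{(\log p)/p}$, respectively.

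The reduction rests on two observations. First, convolving a planted clique instance with $\theta$, block by block, turns the hidden clique into a hidden relabeling of $\theta$. The cost in signal strength is the largest blockwise Fourier coefficient of $\theta$. Second, under an exchangeable prior the moments of these coefficients are controlled by the moments of $\langle\theta,\theta'\rangle$. So the low-degree calculation itself certifies that the reduction works.

### 1.3. Related works

Reductions to Gaussian models are known for specific signals. These include submatrices [21], sparse rank-one matrices [7], sparse matrices [10], planted subtensors [20] and tensor PCA [5]. The closest work is that of Brennan and Bresler [5]. They introduced the partite hypotheses, and the technique of applying a linear map to a Gaussianized instance and then restoring white noise; see also [8]. We use this technique, together with a variant of the Gaussianization in [21]. In those papers the linear map is designed for the target signal. The convolution that serves all signals, and its control by the low-degree likelihood ratio, are to our knowledge new.

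Low-degree bounds are known to imply lower bounds for several restricted classes of procedures [1, 6, 17]; see also [11]. Arbitrary planted subgraphs have been analyzed for low-degree polynomials in [12, 26].

Nagda and Raghavendra [23], following Hirahara and Shimizu [14], showed under the planted clique hypothesis that low-degree polynomials attain the optimal advantage for planted clique. Their general theorem sharpens the hardness of a problem that is already assumed hard. Section 4.3 borrows their idea of removing the low-degree part of a test and applying a noise operator. Here the hardness of the target problem is proved by the reduction.

### 1.4. Organization of the paper

Section 2 defines the norm and the linear-time test. Section 3 specifies the model of computation. Section 4 states the main theorems, constructs the reduction and proves the theorems. Section 5 discusses extensions and limitations. The lemmas are proved in Section 6.

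### 1.5. Notation

For vectors and arrays, $\langle\cdot,\cdot\rangle$, $\|\cdot\|_F$ and $\|\cdot\|_\infty$ are the entrywise inner product, Euclidean norm and maximum norm. For linear maps, $\|\cdot\|$ is the operator norm. For functions of $X$, $\|\cdot\|_r$ is the norm in $L^r(\mathbb P_0)$. We write $\varphi$ and $\Phi$ for the standard normal density and distribution function, and $\mathsf{TV}$ for total variation. The symbols $Z,Z',Z^{(j)}$ denote independent standard Gaussian arrays. Throughout, $\ell=(d+1)\log p$.

## 2. Test statistics for an arbitrary signal

A *pattern* $\tau$ consists of a surjection $s:[d]\to[r]$ and a partition $[r]=I_1\cup I_2\cup I_\infty$ into possibly empty sets. All patterns are allowed when $G=S_p$. When $G=S_p^d$, the map $s$ must be the identity. Write $\theta^s_{i_1\dots i_r}=\theta_{i_{s(1)}\dots i_{s(d)}}$ for the corresponding diagonal of $\theta$, and set
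$$|\theta|_\tau=p^{-|I_1|/2-|I_2|/4}\max_{i_{I_\infty}}\Big(\sum_{i_{I_2}}\Big(\sum_{i_{I_1}}\theta^s_i\Big)^2\Big)^{1/2},\qquad \|\theta\|_G=\max_\tau|\theta|_\tau .\tag{3}$$
Thus each index is summed, aggregated in $\ell_2$, or maximized over. The associated statistic is
$$T(X)=\max_\tau\big\{|X|_\tau^2-p^{|I_2|/2}\big\}.$$
It takes $O(p^d)$ arithmetic operations and does not depend on $\mathcal M$.

**Lemma 1.** *We have $\mathbb P_0\{T>4\ell\}=O(1/p)$. If $\|\theta\|_G^2\ge12\ell$, then $\mathbb P_\theta\{T<6\ell\}\le2/\ell$.*

In the other direction, a signal of bounded norm is low-degree hard after random relabeling.

**Lemma 2.** *Let $\|\theta\|_G\le1$, let $\pi$ be uniform on $G$, and suppose $n=dD\le p/2$. Then*
$$\mathbb E\langle\theta,\pi\theta\rangle^D\le(2n^3)^n .$$

## 3. Discretized model

As in [21], tests receive their input to finite precision. Let $[x]_t$ be the result of clipping $x$ to $[-2^t,2^t]$ and rounding down to a multiple of $2^{-t}$. This operation acts entrywise on arrays. An *efficient test* is a sequence of randomized Boolean circuits of size polynomial in $p$, applied to $[X]_t$ for some polynomially bounded integer $t=t(p)\ge0$. We use circuits because our signals are arbitrary and need not be efficiently computable.

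The next lemma lets us replace real arithmetic by finite-precision arithmetic.

**Lemma 3.** *Let $Y\sim\mathbb P_\theta$, and let $\widetilde Y$ be any random array on the same probability space. For every $w>t$,*
$$\mathbb P\{[Y]_t\ne[\widetilde Y]_t\}\le\mathbb P\{\|Y-\widetilde Y\|_\infty>2^{-w}\}+4p^d2^{t-w}.$$

**Remark 1.** Take $t=\lceil2d\log_2p\rceil$ and define $\phi_G=\mathbf 1\{T([X]_t)>5\ell\}$. For large $p$, this test accepts whenever $T(X)\le4\ell$ and rejects whenever $T(X)\ge6\ell$.

Indeed, if an entry is clipped, then both $T(X)$ and $T([X]_t)$ exceed $5\ell$. Otherwise, since $|\cdot|_\tau$ is a seminorm bounded by $p^{d/2}\|\cdot\|_\infty$, rounding changes $|X|_\tau$ by at most $p^{-3d/2}$. This is less than the gaps between the numbers $(p^{|I_2|/2}+j\ell)^{1/2}$, $j=4,5,6$.

## 4. Complexity theoretic limits

**Definition 2.** Consider the vertices $(a,y)$ with $a\in[K]$ and $0\le y<m$. Those with the same $a$ form a *part*. An *edge* is a set of $d$ vertices from distinct parts. In the problem $\mathsf{PC}_d(K,m,\gamma)$ we observe a sign $A_e$ for each edge $e$.

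- Under the null, the signs are independent and uniform.
- Under the alternative, $x_1,\dots,x_K$ are independent and uniform on $\{0,\dots,m-1\}$, and the vertices $(a,x_a)$ are called *planted*. Given $x$, the signs are independent. The mean of $A_e$ is $\gamma$ if all vertices of $e$ are planted, and zero otherwise.

**Hypothesis 1 (order $d$).** *For each $\delta\in(0,1)$, every sequence of randomized polynomial-size circuits for $\mathsf{PC}_d(\lfloor m^{1-\delta}\rfloor,m,m^{-\delta})$ has Type-I+II error with positive lower limit as $m\to\infty$.*

The case $\gamma=1$ is the partite planted clique problem, on graphs if $d=2$ and on hypergraphs if $d\ge3$. Brennan and Bresler [5, Section 2] conjecture that it is hard when $K=o(\sqrt N)$, where $N=Km$. Their conjecture, read for circuits and all large sizes, implies Hypothesis 1: resampling each sign with probability $1-\gamma$ turns a clique instance into an instance with parameter $\gamma$.

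Our main result is as follows.

**Theorem 1.** *Assume Hypothesis 1 of order $d$. Let $\Pi=\Pi_p$ be exchangeable, low-degree hard priors on $\mathbb R^{[p]^d}$. Fix $\varepsilon\in(0,1)$, $c>0$ and an integer $D\ge(6c+5)/\varepsilon$, and let $0\le\lambda=\lambda(p)\le p^{-\varepsilon}$. Then every efficient test $\phi$ satisfies, for all sufficiently large $p$,*
$$\Big|\,\mathbb E_{\Pi,\lambda}\phi-\mathbb E_0\big[\phi\,L^{\le D}_{\Pi,\lambda}\big]\Big|\le p^{-c}.\tag{4}$$
*In particular,*
$$\mathbb P_0\{\phi=1\}+\mathbb P_{\Pi,\lambda}\{\phi=0\}\ge1-O(p^{-\varepsilon}).\tag{5}$$

Inequality (4) says that efficient tests behave as if the truncated likelihood ratio were the true one. It therefore yields a computational Neyman–Pearson lemma. The advantage $\mathbb E_{\Pi,\lambda}\phi-\mathbb E_0\phi$ of an efficient test is at most $\mathbb E_0(L^{\le D}_{\Pi,\lambda}-1)_++p^{-c}$. This is attained up to $O(p^{-c})$ by evaluating $L^{\le D}_{\Pi,\lambda}$ to accuracy $p^{-c}$ and rejecting when the result exceeds one.

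**Theorem 2.** *Let $\mathcal M=\mathcal M_p$ be any nonempty $G$-invariant sets.*

*(a) If $\inf_{\theta\in\mathcal M}\|\theta\|_G\ge\sqrt{12(d+1)\log p}$, then the test of Remark 1 satisfies $\mathcal E(\phi_G)\to0$.*

*(b) Assume Hypothesis 1 of order $d$. If $\inf_{\theta\in\mathcal M}\|\theta\|_G\le p^{-\varepsilon}$ for a fixed $\varepsilon>0$, then $\liminf\mathcal E(\phi)\ge1$ for every efficient test $\phi$.*

**Theorem 3.** *Suppose that (5) holds for arrays of order $2d$, for all $\Pi$, $\varepsilon$, $\lambda$ and $\phi$ as in Theorem 1. Then Hypothesis 1 of order $d$ holds. Hence (5) holds for all orders if and only if Hypothesis 1 does.*

Section 4.1 describes the reduction in real arithmetic, and Section 4.2 implements it with circuits. The theorems are proved in Sections 4.3 and 4.4.

### 4.1. Planted clique and arbitrary signals

Let $\gamma\in(0,1]$, and let $m\ge\sqrt p$ be an integer with $\kappa=\lfloor p/m\rfloor\ge d$. Set
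$$R=\frac m\kappa\ge1,\qquad M=\sqrt{2\ell},\qquad \mu=\frac{\gamma}{3M},\qquad \nu=\frac{\mu}{d^{\,d}R^{(d-1)/2}} .\tag{6}$$
Split $[p]$ into blocks $B_1,\dots,B_\kappa$ of sizes $m\le b_a<2m$, and identify $B_a$ with the cyclic group $\mathbb Z_{b_a}$. The index set $[p]^d$ is then the disjoint union of the *cells* $B_{a_1}\times\dots\times B_{a_d}$, each of which is an abelian group. For an array $\theta$, let $C_\theta$ be convolution with $\theta$ within each cell:
$$(C_\theta y)_i=\sum_{j\text{ in the cell of }i}\theta_{i-j}\,y_j .$$
The characters of the cells, extended by zero, form an orthogonal basis of eigenvectors. There are $p^d$ of them, and
$$\|C_\theta\|=\max_\chi|\langle\theta,\chi\rangle| .\tag{7}$$

The input is an instance of $\mathsf{PC}_d(2\kappa,m,\gamma)$. For $a\le\kappa$, identify the vertex $(a,y)$ with the element $y$ of $B_a$. Call the other $\kappa$ parts *spare*. Let $u_x\in\{0,1\}^p$ be the indicator of the planted vertices in the first $\kappa$ parts. Let $\sigma_x\in S_p$ translate each $B_a$ by $x_a$. On the cell $B_{a_1}\times\dots\times B_{a_d}$, the array $u_x^{\otimes d}$ is the point mass at $(x_{a_1},\dots,x_{a_d})$. This gives the identity on which the reduction rests:
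$$C_\theta\,u_x^{\otimes d}=\sigma_x\theta .\tag{8}$$

For a linear map $F$ with $\|F\|\le1$, define the randomized map
$$\mathcal W_F(y)=Fy+(I-FF^\top)^{1/2}Z .$$
It sends $N(v,I)$ to $N(Fv,I)$ for every $v$.

**Randomized reduction.** Fix $\theta$ with $\|C_\theta\|\le\nu$.

*(1) Gaussianization.* Let $c_0=\mathbb P\{|N(\mu,1)|\le M\}/\mathbb P\{|N(0,1)|\le M\}$ and
$$g(z)=\gamma^{-1}\big(e^{\mu z-\mu^2/2}-c_0\big)\mathbf 1\{|z|\le M\}.$$
Independently for each edge, draw $W_e$ from the density $(1+A_eg)\varphi$.

*(2) Completion.* Call $S$ *admissible* if it consists of $r\in[d]$ vertices from distinct nonspare parts. There are $n_r=\binom{\kappa}{d-r}m^{d-r}$ edges whose set of nonspare vertices is exactly $S$. Let $\overline W_S$ be the sum of $W_e$ over these edges, divided by $\sqrt{n_r}$. Put $\mu_r=\mu\binom{\kappa}{d-r}/\sqrt{n_r}$.

For $i\in[p]^d$, let $S(i)=\{i_1,\dots,i_d\}$. Define
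$$(F\overline W)_i=\frac{\nu}{\mu_{|S(i)|}}\,\overline W_{S(i)}$$
if $S(i)$ is admissible, and $(F\overline W)_i=0$ otherwise. Set $Y=\mathcal W_F(\overline W)$.

*(3) Convolution.* Output $X=\mathcal W_{C_\theta/\nu}(Y)$.

**Lemma 4.** *The functions $(1\pm g)\varphi$ are probability densities. If $\mathbb EA_e=0$, then $W_e\sim N(0,1)$. If $\mathbb EA_e=\gamma$, then $\mathsf{TV}(W_e,N(\mu,1))\le2p^{-d-1}$.*

**Theorem 4.** *Let $\|C_\theta\|\le\nu$. Under the null of $\mathsf{PC}_d(2\kappa,m,\gamma)$, the output has law $\mathbb P_0$. Under the alternative, conditionally on $x$, its law is within $1/p$ of $\mathbb P_{\sigma_x\theta}$ in total variation.*

*Proof.* We first check that $\|F\|\le1$. Since $\binom\kappa j\ge(\kappa/d)^j$ for $j\le d$, we have $\mu_r\ge\mu(dR)^{-(d-1)/2}$. Hence $\nu/\mu_r\le d^{-d/2}$. The columns of $F$ have disjoint supports of size at most $d^d$, so $\|F\|\le1$.

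Under the null, $W$ is standard Gaussian. Distinct sets $S$ use disjoint sets of edges, so $\overline W$ is standard Gaussian. The same then holds for $Y$ and $X$.

Under the alternative, condition on $x$. There are $\binom{2\kappa}d\le p^d/2$ planted edges. By Lemma 4, at a total variation cost of $1/p$ we may take the $W_e$ to be independent unit-variance Gaussians, with mean $\mu$ on planted edges and zero elsewhere. The $\overline W_S$ are then independent unit-variance Gaussians.

If all vertices of $S$ are planted, exactly $\binom\kappa{d-r}$ of its edges are planted, and $\overline W_S$ has mean $\mu_r$. Otherwise its mean is zero. Thus $Y\sim N(\nu u_x^{\otimes d},I)$. By (8), $X\sim N(\sigma_x\theta,I)$. ∎

The next lemma links the condition of Theorem 4 to the low-degree likelihood ratio.

**Lemma 5.** *Let $\theta,\theta'$ be independent draws from an exchangeable prior. For every even $Q\ge2$,*
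$$\mathbb E\|C_\theta\|^Q\le p^d\,2^Q\,(4d^2R+dQ)^{dQ/2}\,\big(\mathbb E\langle\theta,\theta'\rangle^Q\big)^{1/2}.$$

### 4.2. Polynomial-size reduction for discretized models

The procedure in Section 4.3 runs the reduction and then makes polynomially many calls to an efficient test. The argument of each call is a random relabeling of a linear function of $W$ and auxiliary standard Gaussians. The matrix of this function has orthonormal rows.

Hard-wire the entries of these matrices, and the constants in $g$, to $w+O(\log p)$ bits. Sample the scalar variables to the same accuracy by inverting their distribution functions, which are explicit in terms of $\Phi$. Sample permutations from fair bits with exponentially small error. For polynomially bounded $w$, this gives a circuit of polynomial size. With probability $1-o(1)$ it computes all the arguments to entrywise accuracy $2^{-w}$.

After the single replacement of $W$ made in the proof of Theorem 4, each argument is Gaussian with identity covariance, given $x$ and the relabeling. Take $w=t+C\log_2p$ with $C$ large. By Lemma 3 and a union bound, with probability $1-o(1)$ every call receives the same quantized input as in real arithmetic. It therefore suffices to analyze the real-valued procedure.

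### 4.3. Proof of Theorem 1

Let $U_\rho f(y)=\mathbb Ef(\rho y+\sqrt{1-\rho^2}\,Z)$ be the Ornstein–Uhlenbeck operator. It multiplies the degree-$j$ Hermite component of $f$ by $\rho^j$. We use two dimension-free inequalities:
$$\|U_\rho f\|_4\le\|f\|_2\quad(0\le\rho\le3^{-1/2}),\qquad\qquad \mathbb E_0\Big[\frac1{U_{1/2}\mathbf 1_B}\Big]\le\frac1{\mathbb P_0(B)^{2}} .\tag{9}$$
The first is Nelson's hypercontractive inequality [24]. The second is the case $r=1/2$, $s=-1$ of Borell's reverse inequality [4]. That inequality states that $\|U_\rho f\|_s\ge\|f\|_r$ when $f\ge0$, $s<r<1$ and $\rho^2\le(1-r)/(1-s)$.

Suppose that (4) fails for infinitely many $p$, and consider only large such $p$. Put
$$\eta=p^{-c},\qquad\beta=p^{-2c-1},\qquad\rho=p^{-\varepsilon/2},\qquad\lambda'=\lambda/\rho\le p^{-\varepsilon/2}.$$

$1^\circ$ *An invariant event that is much likelier under the alternative.* Let $f(y)\in[0,1]$ be the probability that $\phi$ rejects $[\pi y]_t$, where $\pi$ is uniform on $S_p$. Let $f^{\le D}$ be its projection in $L^2(\mathbb P_0)$ onto polynomials of degree at most $D$. Define
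$$q=U_\rho f^{\le D},\qquad h=U_\rho f-q .$$
The functions $f$, $q$ and $h$ are $S_p$-invariant.

The measures $\mathbb P_0$, $\mathbb P_{\Pi,\lambda}$ and the polynomial $L^{\le D}_{\Pi,\lambda}$ are also invariant. So, by (1), the difference in (4) equals $\mathbb E_{\Pi,\lambda}[f-f^{\le D}]$. By the definition of $U_\rho$, this is $\mathbb E_{\Pi,\lambda'}h$. Moreover, $f-f^{\le D}$ has norm at most one and no Hermite components of degree at most $D$. Therefore
$$|\mathbb E_{\Pi,\lambda'}h|>\eta,\qquad\mathbb E_0h^2\le\rho^{2D}=p^{-\varepsilon D}.\tag{10}$$

By (1), (2) and (9),
$$\mathbb E_{\Pi,\lambda'}q^2=\mathbb E_0\big[q^2L^{\le2D}_{\Pi,\lambda'}\big]\le\|q\|_4^2\,\big\|L^{\le2D}_{\Pi,1}\big\|_2=O(1).$$
Hence $\mathbb E_{\Pi,\lambda'}h^2\le C$ for a constant $C$. Let $E=\{|h|\ge\eta/2\}$. The Cauchy–Schwarz inequality gives $\eta\le\eta/2+(C\,\mathbb P_{\Pi,\lambda'}(E))^{1/2}$, so
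$$\mathbb P_{\Pi,\lambda'}(E)\ge\eta^2/(4C)\ge2\beta .\tag{11}$$

$2^\circ$ *Choice of a signal.* Take
$$\delta=\frac{\varepsilon}{4d+8},\qquad m=\big\lceil(2p)^{1/(2-\delta)}\big\rceil,\qquad\gamma=m^{-\delta}.$$
For large $p$ we have $m\ge\sqrt p$, $\kappa\ge d$, $2\kappa\le\lfloor m^{1-\delta}\rfloor$, $R\le p^\delta$ and $\gamma\ge p^{-\delta}$. Fix an even $Q\ge(d+2c+2)/\delta$. Lemma 5, low-degree hardness and Markov's inequality give
$$\Pi\big\{\|C_\theta\|>p^\delta R^{d/2}\big\}=O(p^{d-\delta Q})<\beta .$$
In view of (11), there is an array $\theta$ with
$$\|C_\theta\|\le p^{\delta(1+d/2)}\qquad\text{and}\qquad\mathbb P_{\lambda'\theta}(E)\ge\beta .$$

Put $\theta^*=2\lambda'\theta$. By (6),
$$\|C_{\theta^*}\|/\nu=O\big(p^{-\varepsilon/2+\delta(d+3/2)}\sqrt{\log p}\big)=o(1),$$
so Theorem 4 applies to $\theta^*$.

$3^\circ$ *A test for planted clique.* Given an instance of $\mathsf{PC}_d(\lfloor m^{1-\delta}\rfloor,m,\gamma)$, keep $2\kappa$ parts and run the reduction with $\theta^*$. From its output $X$, form
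$$X^{(j)}=\tfrac12X+\tfrac{\sqrt3}2Z^{(j)},\qquad j=1,\dots,n,\qquad n=\lceil p^2\beta^{-2}\rceil .$$
Compute an estimate $\widehat h_j$ of each $h(X^{(j)})$ as follows, and reject if $\max_j|\widehat h_j|\ge3\eta/8$.

Estimate $U_\rho f(X^{(j)})$ by averaging $\lceil p\eta^{-2}\rceil$ calls to $\phi$ on $[\pi(\rho X^{(j)}+\sqrt{1-\rho^2}\,Z')]_t$, with fresh $\pi$ and $Z'$ each time. By Hoeffding's inequality, the error exceeds $\eta/16$ with probability at most $2e^{-p/128}$.

The polynomial $q$ has $O(p^{dD})$ coefficients in the orthonormal Hermite basis, each at most one in absolute value. We hard-wire them to $O(\log p)$ bits. Since $\|\theta^*\|_\infty\le\|C_{\theta^*}\|\le1$, all entries of all the $X^{(j)}$ are at most $p$ in absolute value with probability $1-o(1)$. On this event, $O(\log p)$ bits of precision suffice to evaluate $q(X^{(j)})$ within $\eta/16$.

Thus, with probability $1-o(1)$, we have $|\widehat h_j-h(X^{(j)})|\le\eta/8$ for all $j$.

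$4^\circ$ *Error probabilities.* Under the null, each $X^{(j)}$ has law $\mathbb P_0$. By (10) and the choice of $D$,
$$\mathbb P\Big\{\max_j|h(X^{(j)})|\ge\eta/4\Big\}\le16\,n\,\eta^{-2}p^{-\varepsilon D}=O(p^{6c+4-\varepsilon D})=O(1/p).$$
So the Type-I error tends to zero.

Under the alternative, condition on $x$. At a total variation cost of $1/p$, we may write $X=2v+Z$ with $v=\lambda'\sigma_x\theta$. Since $E$ is invariant, the set $B=E-v$ has $\mathbb P_0(B)=\mathbb P_{\lambda'\theta}(E)\ge\beta$.

Given $Z$, the events $\{X^{(j)}\in E\}$ are independent, each with probability $U_{1/2}\mathbf 1_B(Z)$. By (9) and Markov's inequality, this probability is at least $\beta^2/p$ outside an event of probability $1/p$. In that case some $X^{(j)}$ lies in $E$, except with probability at most $e^{-p}$. So the Type-II error also tends to zero.

By Section 4.2, the test is implemented by circuits of size polynomial in $p\le m^2$. Its error tends to zero along an infinite sequence of values of $m$, contradicting Hypothesis 1. This proves (4).

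Finally, (2) gives $\|L^{\le D}_{\Pi,\lambda}-1\|_2\le\lambda\|L^{\le D}_{\Pi,1}\|_2=O(p^{-\varepsilon})$. Together with (4) for $c=\varepsilon$, this proves (5). ∎

### 4.4. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Part (a) follows from Lemma 1 and Remark 1.

For (b), we may assume $\varepsilon<1$. Choose $\theta\in\mathcal M$ with $\|\theta\|_G\le\lambda:=p^{-\varepsilon/2}$, and let $\Pi$ be uniform on the $G$-orbit of $\theta/\lambda$. This prior is exchangeable, and it is low-degree hard by Lemma 2. Since $\mathcal M$ is invariant, $\mathbb P_{\Pi,\lambda}$ is a mixture of distributions in the alternative. Now apply (5). ∎

*Proof of Theorem 3.* Take $p=m$, and identify $\{0,\dots,m-1\}$ with $[m]$. Let $x:[m]\to[m]$ be a uniformly random function, and let $u_{ay}=\mathbf 1\{x_a=y\}$. Let $\Pi$ be the law of $u^{\otimes d}$, an array of order $2d$.

Relabeling by $\pi$ replaces $x$ with $\pi x\pi^{-1}$, so $\Pi$ is exchangeable. The overlap $\langle\theta,\theta'\rangle$ is the $d$th power of a $\mathrm{Binomial}(m,1/m)$ variable. Its moments are bounded, so $\Pi$ is low-degree hard.

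Fix $\delta\in(0,1)$, put $K=\lfloor m^{1-\delta}\rfloor$, and define $\lambda$ by $2\Phi(\lambda)-1=m^{-\delta}$. Then $\lambda\le m^{-\delta/2}$ for large $m$. For an edge $e=\{(a_1,y_1),\dots,(a_d,y_d)\}$ with $a_1<\dots<a_d\le K$, let $A_e$ be the sign of $X_{a_1y_1\dots a_dy_d}$. This sign can be read from $[X]_t$.

The map $X\mapsto A$ sends $\mathbb P_0$ and $\mathbb P_{\Pi,\lambda}$ exactly to the null and the alternative of $\mathsf{PC}_d(K,m,m^{-\delta})$. By (5), the error of every polynomial-size test for that problem has lower limit at least one. ∎

## 5. Discussion

### 5.1. Logarithmic loss under a stronger hypothesis

The factor $p^\varepsilon$ comes from the polynomial slack in Hypothesis 1. The reduction itself loses only logarithms. Suppose that $\Pi$ is exchangeable and $\|L^{\le Q}_{\Pi,1}\|_2=O(1)$ for $Q=2\lceil\log p\rceil$. Take $\gamma=1$ and $m=\lceil\sqrt{p\log p}\,\rceil$, so that $R\asymp\log p$ and $\nu\asymp(\log p)^{-d/2}$.

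By (2), $\mathbb E\langle\theta,\theta'\rangle^Q=O(Q!)$. Lemma 5 then gives $\|C_\theta\|=O((\log p)^{(d+1)/2})$ with probability at least $1-1/p$. Let $\lambda\le c_1(\log p)^{-d-1/2}$ for a small constant $c_1$. Draw $\theta\sim\Pi$ and run the reduction with $\lambda\theta$, returning pure noise if $\|C_{\lambda\theta}\|>\nu$.

Since $\sigma_x\theta\sim\Pi$, the null is mapped to $\mathbb P_0$ and the alternative to within $2/p$ of $\mathbb P_{\Pi,\lambda}$. Detection at this level is therefore as hard as partite planted clique with $K\asymp\sqrt{N/\log N}$.

### 5.2. Rectangular matrices and independent samples

A random $p^r\times p^s$ matrix whose law is invariant under row permutations and under column permutations is an exchangeable array of order $r+s$. Theorem 1 therefore applies to it, under Hypothesis 1 of that order. This covers $p^r$ independent samples from any Gaussian location mixture with finite moments in dimension $p^s$, when the coordinates are randomly relabeled. One such model is $N(0,I+\Sigma)$ with an arbitrary positive semidefinite $\Sigma$.

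### 5.3. Hardness of estimation

In the setting of Theorem 1, every efficient estimator $\widehat v$ with $\|\widehat v\|_F=1$ satisfies $\langle\widehat v,\lambda\theta\rangle\to0$ in probability.

To see this, split an observation $X'=\sqrt2\lambda\theta+Z$ into $X^\pm=(X'\pm Z')/\sqrt2$. Given $\theta$ and $\widehat v(X^+)$, the statistic $\langle\widehat v(X^+),X^-\rangle$ has law $N(\langle\widehat v,\lambda\theta\rangle,1)$. Under the null it has law $N(0,1)$. If the claim failed, rejecting when its absolute value exceeds one would contradict (5).

Consequently, no efficient estimator improves on the squared Frobenius loss of the zero estimator by more than $o_P(1)$. This condition need not be tight, since estimation can be harder than detection.

### 5.4. Limitations

Our results determine exponents and do not identify sharp constants. They concern additive Gaussian noise of known variance. In particular, they do not apply to the edge-resampling models in the counterexamples [9, 22], or to priors without symmetry, for which see [15].

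We do not know whether Hypothesis 1 follows from the ordinary planted clique hypothesis used in [21]. By Theorem 3, deriving (5) for all orders from the ordinary hypothesis is equivalent to proving that implication.

## 6. Proofs

### 6.1. Proof of Lemma 1

Fix a pattern $\tau$ and a value of $i_{I_\infty}$, and put $n=p^{|I_2|}$. Since $s$ is surjective, the $n$ variables $p^{-|I_1|/2}\sum_{i_{I_1}}X^s_i$ are independent Gaussians of unit variance. Let $V$ be the sum of their squares. Then $T$ is the maximum of $(V-n)/\sqrt n$ over $O(p^d)$ such choices.

Under $\mathbb P_0$, the chi-square bound of [19, Lemma 1] gives
$$\mathbb P\{V-n\ge2\sqrt{n\ell}+2\ell\}\le e^{-\ell}=p^{-d-1}.$$
Since $2\sqrt{n\ell}+2\ell\le4\ell\sqrt n$, a union bound proves the first claim.

Under $\mathbb P_\theta$, choose $\tau$ and $i_{I_\infty}$ attaining $a=\|\theta\|_G^2$. Then $(V-n)/\sqrt n$ has mean $a$ and variance $2+4a/\sqrt n\le6a$. By Chebyshev's inequality, it is below $a/2$ with probability at most $24/a\le2/\ell$. ∎

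### 6.2. Proof of Lemma 2

We need a Hölder-type inequality. Its proof uses the entropy method, in the spirit of [13].

**Lemma 6.** *Let $e_1,\dots,e_D$ be subsets of a finite set $V$ such that every element of $V$ lies in at least two of them. Let $f_k:[p]^{e_k}\to\mathbb R$ satisfy*
$$\sum_{i_J}f_k(i_{e_k})^2\le p^{|J|/2}$$
*for every $J\subseteq e_k$ and every value of $i_{e_k\setminus J}$. Then*
$$S:=\sum_{i\in[p]^V}\prod_{k=1}^D|f_k(i_{e_k})|\le p^{|V|/2}.$$

*Proof.* We may assume $V\ne\emptyset$ and $S>0$. Let $\xi$ have probability mass function $S^{-1}\prod_k|f_k|$, and write $\mathsf H$ for entropy. With $w_k=-\mathbb E\log|f_k(\xi_{e_k})|$, we have
$$\log S=\mathsf H(\xi)-\sum_kw_k .\tag{12}$$
For $J\subseteq e_k$, Jensen's inequality gives
$$\mathsf H(\xi_J\mid\xi_{e_k\setminus J})-2w_k=\mathbb E\log\frac{f_k(\xi_{e_k})^2}{\mathbb P(\xi_J\mid\xi_{e_k\setminus J})}\le\frac{|J|}2\log p .\tag{13}$$

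The function $\Psi(A)=\mathsf H(\xi_A)-\frac{|A|}2\log p$ is submodular on subsets of $V$. Let $A_*$ minimize it, so that $\Psi(A_*)\le\Psi(\emptyset)=0$. Apply (13) with $J=e_k\setminus A_*$. Since conditioning reduces entropy,
$$\Psi(A_*\cup e_k)-\Psi(A_*)=\mathsf H(\xi_J\mid\xi_{A_*})-\frac{|J|}2\log p\le2w_k .$$

Among the $D$ sets $A_*\cup e_k$, repeatedly replace two incomparable sets by their union and intersection. This does not increase the sum of the values of $\Psi$, and it preserves the number of sets containing each element. The process stops, because the sum of the squared sizes strictly increases. It ends in a chain, whose two largest members equal $V$ because every element is covered twice. Every other member has $\Psi\ge\Psi(A_*)$. Hence
$$2\big(\Psi(V)-\Psi(A_*)\big)\le\sum_k\big(\Psi(A_*\cup e_k)-\Psi(A_*)\big)\le2\sum_kw_k .$$
So $\Psi(V)\le\sum_kw_k$, and (12) gives $\log S\le\frac{|V|}2\log p$. ∎

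*Proof of Lemma 2.* The tensor $\theta^{\otimes D}$ has $n$ index slots, labeled by $[D]\times[d]$. Averaging over $G$ replaces each entry by its average over the orbit of its index. Hence
$$\mathbb E\langle\theta,\pi\theta\rangle^D=\sum_{\mathcal O}\frac1{|\mathcal O|}\Big(\sum_{i\in\mathcal O}\theta^{\otimes D}_i\Big)^2,\tag{14}$$
where $\mathcal O$ ranges over the $G$-orbits of index tuples.

For $G=S_p$, an orbit is specified by the partition $\mathcal P$ of the slots that records which indices are equal. For $G=S_p^d$, only equalities within each set $[D]\times\{j\}$ are recorded, and we allow only partitions that refine these sets. In either case there are at most $n^n$ orbits, and $|\mathcal O_{\mathcal P}|\ge(p/2)^{|\mathcal P|}$.

For an allowed partition $\mathcal Q$, let $S_{\mathcal Q}$ be the sum of $\theta^{\otimes D}_i$ over all tuples that are constant on each class of $\mathcal Q$. We claim that
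$$|S_{\mathcal Q}|\le p^{|\mathcal Q|/2}.\tag{15}$$
Regard the classes as summation variables. Each of the $D$ factors is a diagonal $\theta^s$ evaluated at some of these variables, and $s$ is the identity when $G=S_p^d$. Call a variable *private* if it occurs in only one factor.

Suppose the $k$th factor has $j_k$ private variables. Summing over them gives $p^{j_k/2}f_k$, where $f_k$ is a function of that factor's remaining variables. By (3), the $f_k$ satisfy the assumption of Lemma 6, with $V$ the set of nonprivate variables. Since $|V|+\sum_kj_k=|\mathcal Q|$, this proves (15).

By Möbius inversion on the partition lattice, or on a product of such lattices, the sum over $\mathcal O_{\mathcal P}$ is a linear combination of the $S_{\mathcal Q}$ with $\mathcal Q$ allowed and at least as coarse as $\mathcal P$. The absolute values of the coefficients sum to at most $|\mathcal P|!\le n^n$. So the sum over $\mathcal O_{\mathcal P}$ is at most $n^np^{|\mathcal P|/2}$ in absolute value. Each term of (14) is therefore at most $2^nn^{2n}$, and the lemma follows. ∎

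### 6.3. Proof of Lemma 3

Suppose that $\|Y-\widetilde Y\|_\infty\le2^{-w}$ and the quantized arrays differ. Then some entry of $Y$ is within $2^{-w}$ of $2^{-t}\mathbb Z$. Since $\varphi$ is unimodal,
$$\sum_{j\in\mathbb Z}\varphi(z+j2^{-t})\le2^t+\varphi(0)\le2^{t+1}\qquad\text{for every }z.$$
Integrating over an interval of length $2^{1-w}$ bounds the probability for one entry by $4\cdot2^{t-w}$. A union bound finishes the proof. ∎

### 6.4. Proof of Lemma 4

The constant $c_0$ is the $\varphi$-weighted average of $e^{\mu z-\mu^2/2}$ over $[-M,M]$. Therefore $\int g\varphi=0$ and
$$|g|\le\gamma^{-1}(e^{\mu M}-e^{-\mu M})=2\gamma^{-1}\sinh(\gamma/3)<0.7 .$$
So $(1\pm g)\varphi$ are densities. The marginal density of $W_e$ is $(1+g\,\mathbb EA_e)\varphi$, which equals $\varphi$ when $\mathbb EA_e=0$.

When $\mathbb EA_e=\gamma$, the density on $[-M,M]$ is $\varphi(z-\mu)+(1-c_0)\varphi(z)$. This is at least $\varphi(z-\mu)$, because $c_0\le1$. The total variation distance is thus at most
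$$\mathbb P\{|N(\mu,1)|>M\}\le e^{-(M-\mu)^2/2}\le e^{1/3-\ell}\le2p^{-d-1}.\qquad∎$$

### 6.5. Proof of Lemma 5

Let $v$ be the real or imaginary part of a character of the cell $B_{a_1}\times\dots\times B_{a_d}$. Let $\pi$ be uniform on $S_p$. By exchangeability and the Cauchy–Schwarz inequality,
$$\mathbb E\langle\theta,v\rangle^Q=\big\langle\mathbb E\,\theta^{\otimes Q},\ \mathbb E(\pi v)^{\otimes Q}\big\rangle\le\big(\mathbb E\langle\theta,\theta'\rangle^Q\big)^{1/2}\big(\mathbb E\langle v,\pi v\rangle^Q\big)^{1/2}.\tag{16}$$

Put $B=B_{a_1}\cup\dots\cup B_{a_d}$ and $b=|B|\le2dm$. The array $v$ is supported on $B^d$, and its entries are at most one in absolute value. Hence $|\langle v,\pi v\rangle|\le N^d$, where $N=|B\cap\pi B|$.

The variable $N$ is hypergeometric. Writing $(\cdot)_j$ for the falling factorial and using $p\ge\kappa m$, we have
$$\mathbb E(N)_j\le(b^2/p)^j\le(4d^2R)^j .$$
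The number of partitions of $n$ points into $j$ classes is at most $\binom njn^{n-j}$. Expanding powers in falling factorials therefore gives
$$\mathbb EN^n\le\sum_{j=0}^n\binom nj n^{n-j}(4d^2R)^j=(4d^2R+n)^n .$$

Use this in (16) with $n=dQ$. For each character $\chi$,
$$|\langle\theta,\chi\rangle|^Q\le2^{Q-1}\big(\langle\theta,\operatorname{Re}\chi\rangle^Q+\langle\theta,\operatorname{Im}\chi\rangle^Q\big).$$
Taking expectations and summing over the $p^d$ characters in (7) proves the lemma. ∎

## References

[1] Bandeira, A. S., El Alaoui, A., Hopkins, S. B., Schramm, T., Wein, A. S. and Zadik, I. (2022). The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. *NeurIPS*.

[2] Barak, B., Hopkins, S., Kelner, J., Kothari, P. K., Moitra, A. and Potechin, A. (2019). A nearly tight sum-of-squares lower bound for the planted clique problem. *SIAM J. Comput.* **48** 687–735.

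[3] Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

[4] Borell, C. (1982). Positivity improving operators and hypercontractivity. *Math. Z.* **180** 225–234.

[5] Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. *COLT*. arXiv:2005.08099.

[6] Brennan, M., Bresler, G., Hopkins, S. B., Li, J. and Schramm, T. (2021). Statistical query algorithms and low-degree tests are almost equivalent. *COLT*.

[7] Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*. arXiv:1806.07508.

[8] Bresler, G. and Jiang, T. (2023). Detection-recovery and detection-refutation gaps via reductions from planted clique. *COLT*. arXiv:2306.17719.

[9] Buhai, R.-D., Hsieh, J.-T., Jain, A. and Kothari, P. K. (2025). The quasi-polynomial low-degree conjecture is false. *FOCS*.

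[10] Cai, T. T. and Wu, Y. (2020). Statistical and computational limits for sparse matrix detection. *Ann. Statist.* **48**. arXiv:1801.00518.

[11] Chen, X. and Li, S. (2026). Rigorous low-degree implications for planted subgraph detection: Noise and treewidth. arXiv:2608.06279.

[12] Elimelech, D. and Huleihel, W. (2025). Detecting arbitrary planted subgraphs in random graphs. arXiv:2503.19069.

[13] Friedgut, E. (2004). Hypergraphs, entropy, and inequalities. *Amer. Math. Monthly* **111** 749–760.

[14] Hirahara, S. and Shimizu, N. (2024). Planted clique conjectures are equivalent. *STOC*. ECCC TR24-058.

[15] Holmgren, J. and Wein, A. S. (2021). Counterexamples to the low-degree conjecture. *ITCS*.

[16] Hopkins, S. B. (2018). *Statistical Inference and the Sum of Squares Method*. Ph.D. thesis, Cornell Univ.

[17] Hsieh, J.-T., Kane, D. M., Kothari, P. K., Li, J., Mohanty, S. and Tiegel, S. (2026). Rigorous implications of the low-degree heuristic. arXiv:2601.05850.

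[18] Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

[19] Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. *Ann. Statist.* **28** 1302–1338.

[20] Luo, Y. and Zhang, A. R. (2022). Tensor clustering with planted structures: Statistical optimality and computational limits. *Ann. Statist.* **50**. arXiv:2005.10743.

[21] Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* **43** 1089–1116.

[22] Mao, S. (2026). The polynomial-time low-degree conjecture is false. arXiv:2607.20318.

[23] Nagda, A. and Raghavendra, P. (2025). On optimal distinguishers for planted clique. arXiv:2505.01990.

[24] Nelson, E. (1973). The free Markoff field. *J. Funct. Anal.* **12** 211–227.

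[25] Wein, A. S. (2025). Computational complexity of statistics: New insights from low-degree polynomials. arXiv:2506.10748.

[26] Yu, X., Zadik, I. and Zhang, P. (2024). Counting stars is constant-degree optimal for detecting any planted subgraph. arXiv:2403.17766.
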